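\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\g}{\mathfrak g}
\newcommand{\n}{\widehat{\mathfrak n}}
\newcommand{\s}{\mathfrak s}
\newcommand{\uu}{\mathfrak u}
\newcommand{\al}{\mathfrak a}
\newcommand{\bl}{\mathfrak b}
\newcommand{\LL}{\mathbb L}
\newcommand{\OO}{\mathbb O}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\K}{\mathcal K}
\newcommand{\hA}{\mathsf A}
\newcommand{\hB}{\mathsf B}
\newcommand{\vac}{|0\rangle}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\hgt}{ht}

\newtheorem{Th}{Theorem}[section]
\newtheorem{Pro}[Th]{Proposition}
\newtheorem{lemma}[Th]{Lemma}
\numberwithin{equation}{section}

\title[Graded unitarity of admissible affine vertex algebras]
{On the graded unitarity of admissible affine vertex algebras of arbitrary type}
\author{Claude}
\date{Autonomous unpublished manuscript}

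\begin{document}
\maketitle

\begin{abstract}
For every simple Lie algebra we prove that infinitely many boundary admissible affine vertex algebras are graded unitary, and that their Higgs chiral rings are the coordinate rings of their associated varieties.
\end{abstract}

\section{Introduction}

The 4D/2D correspondence \cite{BLLPRvR} attaches a vertex algebra to each four dimensional $\mathcal N=2$ superconformal field theory, and its associated variety is expected to be the Higgs branch of the theory \cite{BR}. This vertex algebra is not unitary. It should instead carry a hidden grading, the $R$-charge, which governs the signs of its invariant form and singles out the functions on the Higgs branch. The resulting structure was axiomatized in \cite{ABLR} under the name \emph{graded unitarity}, and its existence was conjectured there for boundary admissible affine vertex algebras.

Let $\g$ be a simple complex Lie algebra, with Coxeter number $h$, dual Coxeter number $\check h$ and lacing number $\check r$. Let $V=\bigoplus_NV_N$ be the simple affine vertex algebra $\LL_k(\g)$. If $k$ is admissible with denominator $q$, the associated variety of $V$ is the closure of a nilpotent orbit $\OO_q$ \cite{Ara}, which Arakawa, van Ekeren and Moreau described by means of a primitive ideal \cite{AvEM}. For $\g$ simply-laced and $k=-\check h+\check h/q$, it is the Higgs branch of an Argyres--Douglas theory whose vertex algebra is $V$ \cite{SXY}.

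For real $k$, the compact form of $\g$ gives an anti-linear involution $\varpi$ of $V$. Together with the invariant bilinear form it yields the Shapovalov form $\langle a,b\rangle=(\varpi a,b)$. In this setting the definition of \cite{ABLR,BG} asks for an exhaustive filtration
$$0=F_{-1}\subset F_0=\C\vac\subset F_1\subset\cdots$$
by $\varpi$-stable graded subspaces, with the conformal vector in $F_1$, such that
\begin{equation}\label{eq:good}
(F_i)_{(n)}F_j\subset F_{i+j}\quad(n<0),\qquad (F_i)_{(n)}F_j\subset F_{i+j-1}\quad(n\ge0),
\end{equation}
and such that $V$ is the direct sum of the spaces $V^R=F_R\cap F_{R-1}^\perp$, with $(-1)^R\langle\,,\rangle$ positive definite on $V^R$. The \emph{Higgs chiral ring} is then $\bigoplus_NV_N/F_{N-1}V_N$. We prove the following.

\begin{Th}\label{MainThm}
Let $k=-\check h+\check h/q$ with $q>1$. Assume that $q\equiv1\pmod{\check r\check h}$, or that $\g$ is simply-laced and $q\equiv-1\pmod{\check h}$.
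\begin{enumerate}
\item $\LL_k(\g)$ is graded unitary, for a unique filtration with $V_1\subset F_1$.
\item Its Higgs chiral ring is $\C[\overline{\OO}_q]$.
\end{enumerate}
\end{Th}

The theorem gives infinitely many levels in every type, the exceptional types included. For $\mathfrak{so}_8$ it covers all nonzero boundary admissible levels. Part (2) is the Higgs branch conjecture of \cite{BR} for these vertex algebras.

The filtration itself exists at every real level (Section \ref{sec:R}). The difficulty lies in \eqref{eq:good}, part of which persists beyond the boundary levels.

\begin{Th}\label{Th:weak}
Let $k=-\check h+p/q$ with $p\ge\check h$, $q>1$ and $q\equiv\pm1\pmod{\check rp}$. Then the filtration of Section \ref{sec:R} satisfies $(F_i)_{(n)}F_j\subset F_{i+j}$ for all $n\in\Z$.
\end{Th}

Some condition on $q$ is needed here. At the admissible level $k=1/2$ for $\mathfrak{sl}_2$, the vector $e_{(-1)}\vac$ lies in $F_0$, while $e_{(-1)}^2\vac$ has negative norm.

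The proof runs as follows. The filtration is built weight by weight from Kostant's Laplacian. We then show that it is compatible with non-integral reflections. Moving in this way among admissible modules, we obtain two opposite linear inequalities between the $R$-charge and the highest $\g$-weight, one for the generators of $\gr V$ and one for its primitive vectors. These leave no room for an operator product that violates \eqref{eq:good}.

The existence results for graded unitarity in the literature concern free fields and their gaugings \cite{ABLR,BG}. For affine vertex algebras and $W$-algebras, necessary conditions were obtained from determinant formulas in \cite{ABLR,BK,Kul}, the filtration being assumed in advance, as proposed in \cite{Song,ABLR}.

Several of our tools have precedents. The splitting of a differential according to $R$-charge, with K\"ahler-type identities, was used for the BRST complex in \cite{BG}. The induction in Section \ref{sec:R} extends the proof of unitarity of integrable modules in \cite{KP}. Its sign rule is modelled on the conjecture of Schmid and Vilonen \cite{SV}; see \cite{Yee} for signatures of Shapovalov forms. The functor in Section \ref{sec:T} is a filtered twisting functor \cite{AS}, suggested by the intertwining functors for Hodge modules in \cite{DV}. We use no result of Hodge theory.

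Finally, we do not settle the whole conjecture of \cite{ABLR}. The congruence on $q$ is essential to our argument in Section \ref{sec:adm}. Also, we do not show that our filtration is the one generated by the currents and the Casimir fields. By uniqueness, it must be so whenever the latter is graded unitary.

\section{$R$-gradings on highest weight modules}\label{sec:R}

Normalize the invariant form of $\g$ by $(\theta|\theta)=2$, where $\theta$ is the highest root. Let $\widehat\g=\g[t,t^{-1}]\oplus\C K\oplus\C D=\n_-\oplus\widehat{\mathfrak h}\oplus\n_+$ be the affine Kac--Moody algebra. We write $\rho$ and $\hat\rho$ for the Weyl vectors of $\g$ and $\widehat\g$, and $\widehat Q$ for the root lattice of $\widehat\g$. For a weight module $M$, let $M[\xi]$ be the weight space of weight $\xi-\hat\rho$. The symbol $[x<0]$ stands for $1$ if $x<0$ and for $0$ otherwise.

Let $\lambda$ be a real weight and $L=\LL(\lambda)$ the simple module with highest weight vector $v_\lambda$. It carries a nondegenerate contravariant Hermitian form with $\langle v_\lambda,v_\lambda\rangle=1$. Put
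$$s(\xi)=\tfrac12\big(|\lambda+\hat\rho|^2-|\xi|^2\big),\qquad C_j=(\Lambda^j\n_-\otimes L)[\xi].$$
Give $\n_-$ its standard positive definite Hermitian form. Let $\partial\colon C_{j+1}\to C_j$ be the Chevalley--Eilenberg differential. Its adjoint $d$ is the differential of $C^\bullet(\n_+,L)$. Kostant's identity reads
\begin{equation}\label{eq:Lap}
d\partial+\partial d=s(\xi)\qquad\text{on }C_\bullet.
\end{equation}
For integrable $L$ this is \cite[Theorem 3.4.2]{Kum}. It extends to Verma modules, hence to $L$: for fixed $\lambda-\xi$ both sides are polynomial in $\lambda$, and the relevant weight spaces of the Verma module and of its simple quotient agree when $\lambda$ is integral and sufficiently dominant.

\begin{Pro}\label{Pro:R}
There is a unique orthogonal decomposition $L=\bigoplus_{R\ge0}L^R$ into $\widehat{\mathfrak h}$-stable subspaces such that $v_\lambda\in L^0$, the form $(-1)^R\langle\,,\rangle$ is positive definite on $L^R$, and $\n_+L^R\subset L^R\oplus L^{R-1}$.
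\end{Pro}

\begin{proof}[Proof of existence]
Let $\xi\ne\lambda+\hat\rho$ and $s=s(\xi)$. Suppose that the decomposition is known in all higher weights. Then $C_j$ is graded by $R$ for $j\ge1$, and has the positive definite form $(x,y)=(-1)^R\langle x,y\rangle$, $x\in C_j^R$. Denote adjoints for this form by $\dagger$.

On $C_{\ge1}$ we have $d=d_0+d_1$, where $d_0$ preserves $R$ and $d_1$ lowers it by one. Hence $\partial=d_0^\dagger-d_1^\dagger$ on $C_{\ge2}$. Put $\Box_i=d_id_i^\dagger+d_i^\dagger d_i$. The homogeneous components of $d^2=0$ and of \eqref{eq:Lap} give $d_0^2=d_1^2=0$ on $C_{\ge1}$ and, on $C_{\ge2}$,
\begin{equation}\label{eq:Kahler}
\Box_0-\Box_1=s,\qquad d_0d_1^\dagger+d_1^\dagger d_0=0,\qquad d_1d_0^\dagger+d_0^\dagger d_1=0.
\end{equation}

Let $U_j=\ker d_0\cap\ker d_1\subset C_j$. Its orthogonal complement is $d_0^\dagger C_{j+1}+d_1^\dagger C_{j+1}$. Since $L$ is simple, $d$ is injective on $C_0$, so $C_0=\partial C_1$. We have $\partial d_0^\dagger=\partial d_1^\dagger$ on $C_2$. Also $d_0^\dagger(d_0^\dagger x+d_1^\dagger y)=\partial d_1^\dagger y$ for $x,y\in C_3$. Therefore
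$$C_0=\partial U_1+\partial d_0^\dagger U_2.$$

For $u,u'\in U_1$ we have $d\partial u=su$, so $\langle\partial u',\partial u\rangle=s\langle u',u\rangle$, and $\partial u$ is orthogonal to $\partial d_0^\dagger U_2$. For $w\in U_2^R$, \eqref{eq:Kahler} gives $d_1d_0^\dagger w=0$ and $dd_0^\dagger w=\Box_0w$. Hence
$$d\partial d_0^\dagger w=-d_0^\dagger\Box_1w+d_1^\dagger\Box_0w\ \in\ C_1^R\oplus C_1^{R+1}.$$
It follows that, for $w'\in U_2$,
$$\langle\partial d_0^\dagger w',\partial d_0^\dagger w\rangle=(-1)^{R+1}(\Box_0w',\Box_1w).$$
The operators $\Box_0,\Box_1$ on $C_2$ are nonnegative and commute, so $(\Box_0w,\Box_1w)\ge0$. Set
$$C_0^R=\partial U_1^{R-[s<0]}+\partial d_0^\dagger U_2^{R-1}.$$
These subspaces span $C_0=L[\xi]$ and are mutually orthogonal. The form $(-1)^R\langle\,,\rangle$ is semidefinite on $C_0^R$, and $dC_0^R\subset C_1^R\oplus C_1^{R-1}$. As the form on $C_0$ is nondegenerate, the sum is direct and the forms are definite.
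\end{proof}

Given such a decomposition, put $F_i=\bigoplus_{R\le i}L^R$. Then $\n_+F_i\subset F_i$ and, by adjunction, $\n_-F_i\subset F_{i+1}$. For any module or complex $M$ filtered in this way, consider the filtered complexes $A(M)=C_\bullet(\n_-,M)$ and $B(M)=C^\bullet(\n_+,M)$, with
$$F_iA(M)=\bigoplus_j\Lambda^j\n_-\otimes F_{i-j}M,\qquad F_iB(M)=C^\bullet(\n_+,F_iM).$$
Write $\hA(M)$ and $\hB(M)$ for the total cohomology of $\gr A(M)$ and $\gr B(M)$. Unless stated otherwise, \emph{degree} means filtration degree. A filtered complex is \emph{strict} if the cohomology of each $F_i$ injects into that of the complex.

\begin{lemma}\label{Lem:support}
\begin{enumerate}
\item $\hA(L)[\xi]=0$ if $s(\xi)<0$, and $\hB(L)[\xi]=0$ if $s(\xi)>0$. If $s(\xi)=0$, then $A(L)[\xi]$ and $B(L)[\xi]$ are strict.
\item Let $\xi\ne\lambda+\hat\rho$. Then
$$F_iL[\xi]=\begin{cases}\{v\in L[\xi]:\n_+v\subset F_i\}&\text{if }s(\xi)\ge0,\\ (\n_-F_{i-1})[\xi]&\text{if }s(\xi)\le0.\end{cases}$$
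\end{enumerate}
\end{lemma}

\begin{proof}
Now \eqref{eq:Kahler} holds on all of $C_\bullet$. The differentials of $\gr B$ and $\gr A$ are $d_0$ and $-d_1^\dagger$, so $\hB=\ker\Box_0$ and $\hA=\ker\Box_1$. This gives the vanishing in (1). If $s=0$, the two kernels coincide and are killed by $d$ and $\partial$, which gives strictness.

On $C_0$ we have $\|d_0v\|^2-\|d_1v\|^2=s\|v\|^2$, and $d$ is injective. So $d_0$ is injective on $C_0$ if $s\ge0$, and $d_1^\dagger$ maps onto $C_0$ if $s\le0$. This proves (2).
\end{proof}

Part (2) determines the filtration inductively, which proves the uniqueness in Proposition \ref{Pro:R}.

Let $\alpha$ be a simple root of $\widehat\g$, and let $\s=\langle e,\alpha^\vee,f\rangle$ be its $\mathfrak{sl}_2$. Put $\mathfrak z=\ker\alpha\subset\widehat{\mathfrak h}$. Write $\n_+=\C e\oplus\uu_+$ and $\n_-=\C f\oplus\uu_-$, where $\uu_\pm$ are the nilradicals of the minimal parabolic subalgebras.

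\begin{lemma}\label{Lem:integral}
Assume that $\langle\lambda,\alpha^\vee\rangle\in\Z_{\ge0}$. Then $\s$ preserves each $L^R$. Moreover, let $\langle\xi,\alpha^\vee\rangle\le0$.
\begin{enumerate}
\item If $\hB(L)[\xi]\neq0$ in degree $r$, then $s_\alpha\xi\ne\xi$ and $\hB(L)[s_\alpha\xi]\ne0$ in degree $r$.
\item If $\hA(L)[\xi]\ne0$ in degree $r$, then either $s_\alpha\xi\ne\xi$ and $\hA(L)[s_\alpha\xi]\ne0$ in degree $r-1$, or $\hA(L)[s_\alpha\xi+\alpha]\ne0$ in some degree $\le r$.
\end{enumerate}
\end{lemma}

\begin{proof}
A $\mathfrak z$-weight space $M$ of $L$ is a finite dimensional $\s$-module. On it write $e=e_0+e_1$ as above, so that $f=e_0^\dagger-e_1^\dagger$ and $\alpha^\vee=[e_0,e_0^\dagger]-[e_1,e_1^\dagger]$. If $R$ is the grading operator, then
$$\tr(e_1e_1^\dagger)=\tr(R\alpha^\vee)=-\sum_{i\ge0}\tr(\alpha^\vee|_{F_iM}).$$
The last traces are nonnegative because $F_iM$ is $e$-stable. Hence $e_1=0$.

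It follows that $X=H(\gr C_\bullet(\uu_-,L))$ and $Y=H(\gr C^\bullet(\uu_+,L))$ are, in each degree, sums of finite dimensional $\s$-modules. We have $\hB(L)=H^\bullet(\C e,Y)$, which gives (1). Since $f$ does not raise $R$, we have $\hA(L)=X\otimes\Lambda(\C f)$ with $f$ in degree one. Then (2) follows from the symmetry of the weights of $X$.
\end{proof}

\section{Non-integral reflections}\label{sec:T}

This section is devoted to the following statement.

\begin{Pro}\label{Pro:exchange}
Let $x=\langle\lambda+\hat\rho,\alpha^\vee\rangle\notin\Z$ and $\lambda'=s_\alpha(\lambda+\hat\rho)-\hat\rho$. Put $L=\LL(\lambda)$ and $L'=\LL(\lambda')$. Suppose that $\hA(L)[\xi]$ (resp.\ $\hB(L)[\xi]$) is nonzero in degree $r$, and let $z=\langle\xi,\alpha^\vee\rangle$.

Then there are $\eta\in\xi+\Z\alpha$ and $\epsilon\in\{0,1\}$ such that $\hA(L')[s_\alpha\eta]$ (resp.\ $\hB(L')[s_\alpha\eta]$) is nonzero in degree $r+[x<0]-\epsilon$, and one of the following holds:
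\begin{itemize}
\item $\eta=\xi$ and $\epsilon=[z<0]$;
\item $|\langle\eta,\alpha^\vee\rangle|>|z|$ (resp.\ $|\langle\eta,\alpha^\vee\rangle|<|z|$).
\end{itemize}
\end{Pro}

\subsection{Rank one}
We consider bounded complexes $M$ of $\s$-weight modules with exhaustive filtrations, bounded below, such that $eF_i\subset F_i$ and $fF_i\subset F_{i+1}$. Then $\gr M$ is a complex of $\C[e,f]$-modules, bigraded by weight and degree. As above we have
$$A(M)[z]=(M_{z+1}\xrightarrow{f}M_{z-1}),\qquad B(M)[z]=(M_{z-1}\xrightarrow{e}M_{z+1}).$$
Let $\Delta(z)$ be the Verma module of highest weight $z-1$, filtered by the powers of $f$.

Call $M$ \emph{finite} if the weights of $H(\gr M)$ are bounded above and $\dim\hA(M)<\infty$. In that case:
\begin{itemize}
\item[$(*)$] in the derived category, $\gr M$ is an iterated extension of shifts of the modules $\gr\Delta(z)$, with one copy generated in degree $r$ for each basis vector of $\hA(M)[z]$ of degree $r$.
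\end{itemize}
Indeed, let $z-1$ be the highest weight of $H(\gr M)$. Since $\gr\Delta(z)=\C[e,f]/(e)$, there is a morphism $\gr\Delta(z)\otimes\hA(M)[z]\to\gr M$ which is an isomorphism on $\hA[z]$. We pass to its cone and repeat. The process ends by the graded Nakayama lemma.

Let $\langle N,M\rangle=C_\bullet(\s,\C\alpha^\vee;N\otimes M)$ be the relative chain complex, filtered with $e$ in degree zero and $f$ in degree one. Its associated graded is the weight zero part of the Koszul complex of $e,f$ on $\gr N\otimes\gr M$. The highest weight vector gives a filtered quasi-isomorphism, up to a homological shift by one,
\begin{equation}\label{eq:pair}
\langle\Delta(z),M\rangle\simeq B(M)[-z].
\end{equation}

Let $G=SL_2$, and let $c_1,c_2$ be the entries of the second row of $g\in G$. For $\vartheta\in(-1,0)$ put
$$\K=c_1^\vartheta\,\C[G][c_1^{-1}],\qquad F_i\K=c_1^{\vartheta-i}\C[G]\quad(i\ge0),\qquad F_{-1}\K=0.$$
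Left and right translation give two commuting filtered actions of $\s$, which are exchanged by $g\mapsto g^{-1}$. For both, $c_1$ is a highest weight vector of weight one. For $z\in\vartheta+\Z$, let $D(z)$ be the complex $B(\K)[z]$ of the left action. It is a complex of $\s$-modules through the right action.

\begin{lemma}\label{Lem:D}
The complex $D(z)$ is finite. The space $\hA(D(z))[z]$ is one dimensional, of degree $[z<0]$. All other nonzero spaces $\hA(D(z))[y]$ have $y\in z+2\Z$ and $|y|<|z|$, and lie in degrees $0$ and $1$. Without filtrations, $D(z)\simeq\Delta(z)$.
\end{lemma}

\begin{proof}
Put $n=z-1-\vartheta=\lfloor z\rfloor$. Let $E_j$ be the simple $\s$-module of highest weight $j$. By the Peter--Weyl theorem, the cohomology of $\gr_0D(z)$ is $c_1^\vartheta E_n$ if $n\ge0$, is zero if $n=-1$, and is $c_1^\vartheta E_{-n-2}$ if $n\le-2$.

For $i\ge1$, the left action of $e$ on $\C[G]/(c_1)$ is surjective with kernel $\C[c_2^{\pm1}]$. So the cohomology of $\gr_iD(z)$ is spanned by $v_i=c_1^{\vartheta-i}c_2^{n+i}$, of right weight $z-1-2n-2i$. The symbol of $f$ is multiplication by $(\vartheta-i)c_2/c_1$. It maps $v_i$ to a nonzero multiple of $v_{i+1}$, and for $n\ge0$ this also holds for $v_0=c_1^\vartheta c_2^n$.

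Hence $\hA$ vanishes in degrees $\ge2$, and the remaining values of $y$ are as follows.
\begin{itemize}
\item If $z>0$, then $y=z-2j$, with $0\le j\le n$ in degree $0$ and $1\le j\le n$ in degree $1$.
\item If $z<0$, then $y=z+2j$, with $1\le j\le-n-1$ in degree $0$ and $0\le j\le-n-1$ in degree $1$.
\end{itemize}
Each of them occurs once. Without filtrations, the cohomology is $c_1^{z-1}\C[c_2/c_1]\cong\Delta(z)$.
\end{proof}

For $M$ with weights in $-\vartheta+\Z$, define $T(M)$ to be $\langle\K,M\rangle$, formed with the right action and shifted homologically by one. The left action makes it a complex of filtered $\s$-modules. By definition and by \eqref{eq:pair}, up to that shift,
$$B(TM)[z]=\langle D(z),M\rangle,\qquad T\Delta(-z)\simeq D(z).$$
Applying $(*)$ to $D(z)$ in the first formula and to $M$ in the second, we get from Lemma \ref{Lem:D}:
\begin{itemize}
\item[(B)] $\hB(TM)[z]$ is a subquotient of the sum of one copy of $\hB(M)[-z]$, with degrees raised by $[z<0]$, and of copies of the spaces $\hB(M)[-y]$ with $|y|<|z|$, with degrees raised by $0$ or $1$.
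\item[(A)] If $M$ is finite, so is $TM$, and the same description holds for $\hA(TM)[z]$ in terms of $\hA(M)$, now with $|y|>|z|$.
\end{itemize}
Here $y\in z+2\Z$, and we only use these statements as upper bounds on graded dimensions.

\subsection{Proof of Proposition \ref{Pro:exchange}}
Take $\vartheta\equiv-x\pmod\Z$ and $X=T(L)$. An element $y\in\widehat\g$ acts on $\varphi\in\K\otimes L$ by
$$(y\varphi)(g)=(\Ad(g^{-1})y)\,\varphi(g).$$
This action commutes with the diagonal action of $\s$ that defines $X$. Using it for $\mathfrak z$ and $\uu_\pm$, and left translation for $\s$, we make $X$ a filtered complex of modules over each of the two parabolic subalgebras. Thus $A(X)$ and $B(X)$ are defined.

For a finite dimensional $\s$-module $E$, the map $u\otimes\varphi\mapsto(g\mapsto g^{-1}u\otimes\varphi(g))$ is $\C[G]$-linear. It therefore gives a filtered isomorphism $E\otimes T(L)\cong T(E\otimes L)$. Consequently
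\begin{equation}\label{eq:commute}
C_\bullet(\uu_-,X)\cong T(C_\bullet(\uu_-,L)),\qquad C^\bullet(\uu_+,X)\cong T(C^\bullet(\uu_+,L)).
\end{equation}
Each $\mathfrak z$-weight space of $C_\bullet(\uu_-,L)$ is finite, by Lemma \ref{Lem:support}(1). So (A) and (B) compare $\hA(X),\hB(X)$ with $\hA(L),\hB(L)$.

We shall show that $X$ is filtered quasi-isomorphic to $L'$, with degrees raised by $[x>0]$, compatibly with $\n_\pm$. The proposition then follows from (A) and (B) on exchanging $L$ and $L'$.

\subsubsection*{The underlying module}
As an $\s$-module, $L$ is a direct sum of simple Verma modules. So the cohomology $H$ of $X$ lies in one homological degree, which is zero after our shift.

The diagonal action of $e$ on $\K\otimes L$ is surjective. Hence $H=Z_{-2}/fZ_0$, where $Z_j$ is the kernel of $e$ in weight $j$. For $y\in\s$ write $\Ad(g^{-1})y=\phi_ee+\phi_0\alpha^\vee+\phi_ff$. On $\varphi\in Z_{-2}$, the two actions of $y$ differ by
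$$-2\phi_0\varphi+\phi_f\,f\varphi=f(\phi_f\varphi)\in fZ_0;$$
compare \cite{DuV}. So $H$ is a $\widehat\g$-module, and the actions of $\n_\pm$ are those induced from $X$.

By \eqref{eq:commute}, \eqref{eq:pair} and the last assertion of Lemma \ref{Lem:D},
\begin{equation}\label{eq:unfiltered}
H_\bullet(\n_-,H)[s_\alpha\xi]\cong H_\bullet(\n_-,L)[\xi],\qquad H^\bullet(\n_+,H)[s_\alpha\xi]\cong H^\bullet(\n_+,L)[\xi].
\end{equation}
Thus $H$ is generated by a vector of weight $\lambda'$ and has no other singular vector. That is, $H\cong L'$.

\subsubsection*{The filtration}
The function $s$ is the same for $\lambda$ and $\lambda'$. Along an $\alpha$-string it is a strictly decreasing function of $|\langle\xi,\alpha^\vee\rangle|$. So (A) and (B) show that $\hA(X)[\xi]=0$ for $s(\xi)<0$ and $\hB(X)[\xi]=0$ for $s(\xi)>0$.

When $s(\xi)=0$, only the first copy in (A) or (B) contributes. By Lemma \ref{Lem:support}(1) and \eqref{eq:unfiltered}, the dimension of $\hA(X)[\xi]$ is then at most that of $H(A(X))[\xi]$, and likewise for $\hB$. Therefore $A(X)[\xi]$ and $B(X)[\xi]$ are strict. In particular $\hA(X)[\lambda'+\hat\rho]$ is a line, of degree $[x>0]$. We shift the filtration of $X$ to make this degree zero.

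We claim that $F_iX[\xi]$ has cohomology only in homological degree zero, where it maps isomorphically onto $F_iL'[\xi]$.

By Lemma \ref{Lem:support}(2) and induction on the $\mathfrak z$-weight, each $\mathfrak z$-weight space of $\gr L$ is finitely generated over $\C[f]$. By (A), only finitely many weights of $H(\gr X)$ lie above a given weight. So we may prove the claim by descending induction on $\xi$.

Let $A^+$ and $B^+$ be the parts of positive exterior degree. In weight $\xi-\hat\rho$ we have exact sequences
$$0\to F_iB^+\to F_iB\to F_iX\to0,\qquad 0\to F_iX\to F_iA\to F_iA^+\to0,$$
and similarly for $L'$. By induction, $F_iA^+$ and $F_iB^+$ have the same cohomology for $X$ as for $L'$. If $s(\xi)>0$, then $F_iB$ is acyclic for both $X$ and $L'$, and the claim follows. If $s(\xi)<0$, we use $F_iA$ in the same way. For $\xi=\lambda'+\hat\rho$ the claim holds by our normalization.

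In the remaining case $s(\xi)=0$, strictness gives $H^j(F_iB)=0$ for $j\le0$ and $H^j(F_iA)=0$ for $j\ge0$. The first sequence shows that $H^j(F_iX)=0$ for $j<0$, and that $H^0(F_iX)$ embeds in $\{v\in L'[\xi]:\n_+v\subset F_i\}$. The second shows that $H^j(F_iX)=0$ for $j>0$, and that the image of $H^0(F_iX)$ contains $(\n_-F_{i-1}L')[\xi]$. Both spaces equal $F_iL'[\xi]$ by Lemma \ref{Lem:support}(2). This proves the claim and the proposition. \qed

\section{Admissible affine vertex algebras}\label{sec:adm}

From now on $V=\LL_k(\g)=\LL(k\Lambda_0)$, where
$$\kappa=k+\check h=p/q,\qquad p\ge\check h,\qquad q=mp\pm1>1,\qquad m\in\check r\Z_{\ge1}.$$
We refer to the two signs as case $(+)$ and case $(-)$.

By Lemma \ref{Lem:integral}, $\g$ preserves each $V^R$. On $\gr V$, the modes $y_{(j)}$ with $y\in\g$ and $j\ge0$ act with degree zero. The modes with $j<0$ act through their symbols, of degree one. Let $\mathcal G$ be the quotient of $\gr V$ by the images of the negative modes, and let $\mathcal P\subset\gr V$ be the common kernel of the positive modes.

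\begin{Pro}\label{Pro:slope}
Let $\mu$ be a dominant weight of $\g$.
\begin{enumerate}
\item If the simple $\g$-module of highest weight $\mu$ occurs in $\mathcal G$ in degree $r$, then $r\ge m(\mu|\rho)$. If it occurs in $\mathcal P$ in degree $r$, then $r\le m(\mu|\rho)$.
\item Let $p=\check h$ and $\mu\ne0$. In case $(+)$ the first inequality is strict. In case $(-)$, with $\g$ simply-laced, the second is strict.
\end{enumerate}
\end{Pro}

\subsection{Alcoves}
Let $\xi_0=k\Lambda_0+\hat\rho$. For $\xi\in\xi_0+\widehat Q$, let $\bar\xi$ be its finite part, and put $s(\xi)=\frac12(|\xi_0|^2-|\xi|^2)$. The values of $s$ form a discrete set.

We use the alcoves of the hyperplanes $(\cdot|\alpha)\in\kappa\Z$, where $\alpha$ is a root of $\g$. The distance $\ell(\al,\al')$ is the number of hyperplanes separating two alcoves. Let $\al_0$ be the fundamental alcove, and let
$$\mathbb A=q\,\al_0=\{c:0<(c|\alpha)<p\ \text{ for all }\alpha>0\}.$$
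The walls of $\mathbb A$ correspond to the \emph{boundary roots}, namely the simple roots of $\g$ and $q\delta-\theta$. For a boundary root $\beta$, the number $\langle\xi_0,\beta^\vee\rangle$ is a positive integer, and it equals $1$ if $p=\check h$. The hyperplanes meeting $\mathbb A$ are $(\cdot|\alpha)=n\kappa$, with $\alpha>0$ and $0<n<q$. Their roots are not integral for $\xi_0$.

To an alcove $\al=w\al_0\subset\mathbb A$, with $w$ in the affine Weyl group, attach the module $L_\al=\LL(w^{-1}\xi_0-\hat\rho)$. Thus $L_{\al_0}=V$. A \emph{class of type $\hA$} is a triple $(\al,\xi,r)$ such that $\hA(L_\al)[w^{-1}\xi]$ is nonzero in degree $r$. Classes of type $\hB$ are defined likewise. By Lemma \ref{Lem:support}, $s(\xi)\ge0$ in type $\hA$ and $s(\xi)\le0$ in type $\hB$. In both types $r\ge0$.

The congruence on $q$ enters through the following definition. Since $\check r$ divides $m$,
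$$\bl(\xi)=\kappa m\bar\xi\pm\al_0$$
is an alcove. As $\bar\xi=\kappa m\bar\xi\pm\bar\xi/q$, it contains $\bar\xi$ whenever $\bar\xi\in\mathbb A$. More generally, let $a$ be a real number with $ma\in\Z$, and let $0<n<q$. Then
\begin{equation}\label{eq:side}
a\ \text{ and the interval }\ \kappa\big(ma\pm(0,1)\big)\ \text{ lie on the same side of }n\kappa.
\end{equation}
Indeed, for $0<a<p$ the interval contains $a$. For $a\le0$ it lies below $\kappa$, and for $a\ge p$ it lies above $(q-1)\kappa$. Put
$$\al_\rho=\bl(\xi_0),\qquad \Phi(\al,\xi)=\tfrac12\big(\ell(\al,\bl(\xi))-\ell(\al,\al_\rho)\big).$$
The \emph{excess} of a class is $\Phi-r$ in type $\hA$, and $r-\Phi$ in type $\hB$.

If $\bar\xi=\mu+\rho$ with $\mu$ dominant, then $\Phi(\al_0,\xi)=m(\mu|\rho)$. The highest weight vectors of $\mathcal G$ and of $\mathcal P$ give classes at $\al_0$ of types $\hA$ and $\hB$ respectively. So Proposition \ref{Pro:slope}(1) will follow once we know that no class has positive excess.

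Let $\al$ have a facet on the hyperplane $H$ of an affine root $\beta$, positive on $\al$. Let $\al'$ be the mirror image of $\al$ in $H$. Number the strips between consecutive hyperplanes parallel to $H$, so that $\al$ lies in strip $0$ and $\al'$ in strip $-1$.

The reflections in these hyperplanes generate a dihedral group. The orbit of $\bl(\xi)$ under it has one member $\bl_j$ in each strip, and contains $\bl(\eta)$ for all $\eta\in\xi+\Z\beta$. Reflecting an alcove in a hyperplane that does not separate it from $\al$ increases its distance to $\al$. Hence the numbers $l_j=\ell(\al,\bl_j)$, $j\ge0$, satisfy
\begin{equation}\label{eq:l}
l_0<l_1<\cdots,\qquad \ell(\al',\bl_{-1-j})=l_j,\qquad \ell(\al,\bl_{-1-j})=\ell(\al',\bl_j)=l_j+1.
\end{equation}

\begin{lemma}\label{Lem:cross}
Let $\al,\al'\subset\mathbb A$ be adjacent along $H$, and let $(\al,\xi,r)$ be a class. Then there is a class $(\al',\eta,r')$ of the same type and at least the same excess, such that either $\eta=\xi$ or $|s(\eta)|<|s(\xi)|$. We call the second case a \emph{fold}. Moreover:
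\begin{enumerate}
\item $r'\ge r-1$, and $r'\ge r$ if $\rho$ lies on the side of $\al'$;
\item for a fold of type $\hA$, we have $|\bar\eta-c|>|\bar\xi-c|$ for all $c\in H$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $x=\langle\xi_0,\beta^\vee\rangle$ and $z=\langle\xi,\beta^\vee\rangle$. Proposition \ref{Pro:exchange} gives a class with $\eta\in\xi+\Z\beta$ and $r'=r+[x<0]-\epsilon$. All assertions except the one on the excess are immediate.

By \eqref{eq:side}, $\bl(\xi)$ and $\bar\xi$ lie on the same side of $H$, and the same holds for $\xi_0$ and $\eta$. Thus $\Phi(\al',\xi)-\Phi(\al,\xi)=[x<0]-[z<0]$. So the excess is unchanged when $\eta=\xi$.

For folds we show that, if $\bar\eta$ is strictly closer to $H$ than $\bar\xi$, then
\begin{equation}\label{eq:fold}
\ell(\al,\bl(\xi))\ge\ell(\al',\bl(\eta))+1.
\end{equation}
Let $j,j'\ge0$ be such that $\bl(\xi)\in\{\bl_j,\bl_{-1-j}\}$ and $\bl(\eta)\in\{\bl_{j'},\bl_{-1-j'}\}$. If the two points lie on the same side of $H$, then $j'\le j-2$. Otherwise their midpoint lies on the side of $\bar\xi$, and \eqref{eq:side} applied to the midpoint gives $j'<j$. In both cases \eqref{eq:fold} follows from \eqref{eq:l}.

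In type $\hB$, \eqref{eq:fold} gives $\Phi(\al',\eta)\le\Phi(\al,\xi)+[x<0]-1$. In type $\hA$ we exchange $(\al,\xi)$ with $(\al',\eta)$ in \eqref{eq:fold}, and get $\Phi(\al',\eta)\ge\Phi(\al,\xi)+[x<0]$. As $0\le\epsilon\le1$, the excess does not decrease.
\end{proof}

\begin{lemma}\label{Lem:boundary}
Let $\al\subset\mathbb A$ have a facet on the wall of a boundary root $\beta$, and let $(\al,\xi,r)$ be a class with $\langle\xi,\beta^\vee\rangle\le0$. Then there is a class $(\al,\eta,r')$ of the same type and at least the same excess, such that either $\eta=s_\beta\xi\ne\xi$ or $|s(\eta)|<|s(\xi)|$. The excess increases strictly for type $\hA$ in case $(+)$, and for type $\hB$ in case $(-)$.
\end{lemma}

\begin{proof}
For $\eta\in\xi+\Z\beta$ with $\langle\eta,\beta^\vee\rangle=z$, write $\Phi(z)$ for $\Phi(\al,\eta)$. Put $m'=m(\beta|\beta)/2\in\Z_{\ge1}$.

In case $(+)$, $\bl(\eta)$ lies in strip $m'z$ and is adjacent to $\bl_{m'z-1}$. In case $(-)$, it lies in strip $m'z-1$ and is adjacent to $\bl_{m'z}$. So $l_{m'z}=l_{m'z-1}+1$ for $z>0$, and \eqref{eq:l} gives
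$$\begin{array}{lll}
(+)&\Phi(-z)=\Phi(z)\quad(z>0),&\Phi(z+2)\ge\Phi(-z)+1\quad(z\ge0),\\
(-)&\Phi(-z)=\Phi(z)+1\quad(z>0),&\Phi(z+2)\ge\Phi(-z)\quad(z\ge0).
\end{array}$$
Now apply Lemma \ref{Lem:integral} to $L_\al$ and the simple root $w^{-1}\beta$.
\end{proof}

\subsection{Proof of Proposition \ref{Pro:slope}(1)}
Suppose that there is a class of positive excess. Choose one with $|s(\xi)|$ minimal, and then with $|\bar\xi-\rho|$ minimal. Transport it along galleries in $\mathbb A$ by Lemma \ref{Lem:cross}. No fold can occur, so at every alcove of $\mathbb A$ we obtain a class of positive excess with the same $\xi$.

If $\langle\xi,\beta^\vee\rangle\le0$ for some boundary root $\beta$, then Lemma \ref{Lem:boundary} contradicts our choice. Hence $\bar\xi\in\mathbb A$, and we may take $\al=\bl(\xi)=w\al_0$. Then $\Phi(\al,\xi)\le0$, which excludes type $\hA$.

In type $\hB$, the weight $w^{-1}\xi$ is strictly dominant, and $\nu=w^{-1}(\xi_0-\xi)$ is a sum of positive roots. Since $0\ge2s(\xi)=2(w^{-1}\xi|\nu)+|\nu|^2$, we get $\nu=0$. Then $r=\Phi=0$, a contradiction. \qed

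\subsection{Proof of Proposition \ref{Pro:slope}(2)}
Call a class \emph{tight} if its excess is zero. By what we have just proved, Lemma \ref{Lem:cross} takes tight classes to tight classes.

As $p=\check h$, the only integral weight in $\mathbb A$ is $\rho$. So if $\bar\xi\ne\rho$, some boundary root satisfies $\langle\xi,\beta^\vee\rangle\le0$. We say that $\xi$ \emph{violates} $\beta$. In the two cases at hand, Lemma \ref{Lem:boundary} shows:
\begin{itemize}
\item[$(\dagger)$] if $\xi$ violates $\beta$, there is no tight class $(\al,\xi,r)$ such that $\al$ has a facet on the wall of $\beta$.
\end{itemize}

\subsubsection*{Case $(+)$, type $\hA$}
Say that a class $(\al,\xi,r)$ is \emph{far} if $|\bar\xi-c|>|\rho-c|$ for some $c\in\overline\al$. Transport a tight far class along a gallery in $\mathbb A$ that follows the segment from $c$ to $\rho$. By the triangle inequality and Lemma \ref{Lem:cross}(2), the inequality persists at the moving point. We obtain a tight class at $\al_\rho$ with $\bar\xi\ne\rho$, and $|s|$ has not increased.

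A class at $\al_0$ with $\bar\xi=\mu+\rho$, where $\mu\ne0$ is dominant, is far: take $c=0$. So it suffices to exclude tight classes at $\al_\rho$ with $\bar\xi\ne\rho$. Choose one with $|s(\xi)|$ minimal, and put $\nu=\bar\xi-\rho$.

We claim that there are a violated root $\beta$, and a point $c\in\overline{\mathbb A}$ on its wall, with $|\bar\xi-c|\ge|\rho-c|$. For $c=\rho-\bar\beta/2$ the condition is $|\nu|^2+(\nu|\bar\beta)\ge0$. It holds by the Cauchy--Schwarz inequality if $\langle\nu,\bar\beta^\vee\rangle\le-2$. If $\langle\nu,\bar\beta^\vee\rangle=-1$, it holds provided that $2|\nu|^2\ge|\beta|^2$.

This leaves only $\g=G_2$, with $\nu$ a short root and no short boundary root violated. With $\alpha_1$ short and $\alpha_2$ long, $\nu$ is then $\alpha_1$, $-\alpha_1-\alpha_2$ or $2\alpha_1+\alpha_2$. The violated root can be taken to be $\alpha_2$, $\alpha_2$ or $q\delta-\theta$ respectively. We take for $c$ the vertex of $\mathbb A$ at which $((c|\alpha_1),(c|\alpha_2))$ is $(0,0)$, $(4/3,0)$ or $(0,2)$ respectively. This proves the claim.

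Transport the class along a gallery that follows the segment from $\rho$ to $c$ and ends at an alcove with a facet on the wall of $\beta$. All points $c'$ of the segment satisfy $|\bar\xi-c'|\ge|\rho-c'|$. A first fold would thus produce a tight far class with smaller $|s|$, contrary to our choice. So no fold occurs, which contradicts $(\dagger)$.

\subsubsection*{Case $(-)$, type $\hB$, $\g$ simply-laced}
We show that there is no tight class with $r>0$. Otherwise, choose one with $|s(\xi)|$ minimal, and transport it to $\al_\rho$ along a minimal gallery. By Lemma \ref{Lem:cross}(1) the degree stays positive, so there is no fold. At $\al_\rho$ we get $\bar\xi\ne\rho$ and
$$r=\frac m2\sum_{\alpha>0}|(\bar\xi-\rho|\alpha)|\ \ge\ m(\theta|\rho)=m(h-1),$$
because $\theta$ is the smallest nonzero dominant element of the root lattice.

Let $\beta$ be a violated root. The alcove $\bl(s_\beta\xi_0)$ is at distance $2m(h-1)$ from $\al_\rho$. As in the proof of Lemma \ref{Lem:boundary}, $s_\beta\al_\rho$ is adjacent to it and one strip nearer. So $\ell(\al_\rho,s_\beta\al_\rho)=2m(h-1)-1$.

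A minimal gallery between these two alcoves crosses the wall of $\beta$ at its middle step, and crosses no other wall of $\mathbb A$. Its first $m(h-1)-1$ steps therefore lead, inside $\mathbb A$, to an alcove with a facet on the wall of $\beta$. Along these steps the degree stays positive, by Lemma \ref{Lem:cross}(1). So again there is no fold, which contradicts $(\dagger)$. \qed

\section{Proof of Theorems \ref{MainThm} and \ref{Th:weak}}

We first note some properties of the filtration of $V$. The space $V_N$ is spanned by products of at most $N$ negative modes, so $V_N\subset F_N$. On a vector of $\g$-weight $\mu$ in $V_N$ we have
\begin{equation}\label{eq:s}
s=\kappa N-\tfrac12(\mu|\mu+2\rho).
\end{equation}
By Lemma \ref{Lem:support}(2), every $\g$-invariant vector of $V_N$ with $N>0$ lies in $F_{N-1}$. In particular the conformal vector lies in $F_1$.

Next, $F_0=\C\vac$. Indeed, $k<0$, so the form is negative definite on $V_1$ and $F_0V_1=0$. If $N\ge2$ were minimal with $F_0V_N\ne0$, this space would be killed by $t\g$, hence by $t\g[t]$. It would then contain a singular vector, which is impossible.

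Finally, the decomposition $V=\bigoplus_R\varpi V^R$ also satisfies the conditions of Proposition \ref{Pro:R}. So $\varpi$ preserves each $V^R$.

\subsection{Proof of Theorem \ref{MainThm}(1) and Theorem \ref{Th:weak}}
For Theorem \ref{Th:weak}, put $\varepsilon(n)=0$ for all $n$. For Theorem \ref{MainThm}, put $\varepsilon(n)=0$ for $n<0$ and $\varepsilon(n)=1$ for $n\ge0$. We prove that
\begin{equation}\label{eq:goal}
a_{(n)}b\in F_{i+j-\varepsilon(n)}\qquad\text{for }a\in F_i,\ b\in F_j.
\end{equation}
We use induction on the sum of the conformal weights of $a$, $b$ and $a_{(n)}b$. Let $y\in\g$ and $l>0$.

If $b=y_{(-l)}b'$ with $b'\in F_{j-1}$, then
$$a_{(n)}b=y_{(-l)}a_{(n)}b'-\sum_{u\ge0}\binom{-l}{u}(y_{(u)}a)_{(n-l-u)}b'.$$
If $a=y_{(-l)}a'$ with $a'\in F_{i-1}$, then
$$a_{(n)}b=\sum_{u\ge0}(-1)^u\binom{-l}{u}\Big(y_{(-l-u)}a'_{(n+u)}b-(-1)^la'_{(n-l-u)}y_{(u)}b\Big).$$
In both cases \eqref{eq:goal} follows from the induction hypothesis, since $\varepsilon$ is nondecreasing and at most $1$.

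We may therefore assume that $a\in E$ and $b\in E'$, where $E\subset V^i$ and $E'\subset V^j$ are simple $\g$-modules, homogeneous for the conformal weight, that inject into $\mathcal G$. Let $\mu,\mu'$ be their highest weights, and let $M$ be the $\g$-module spanned by $E_{(n)}E'$. By the induction hypothesis,
$$y_{(l)}a_{(n)}b=a_{(n)}y_{(l)}b+\sum_{u=0}^l\binom lu(y_{(u)}a)_{(n+l-u)}b\ \in\ F_{i+j-\varepsilon(n)}.$$

Suppose that $M\not\subset F_{i+j-\varepsilon(n)}$, and let $R$ be minimal with $M\subset F_R$. Then the image of $M$ in $\gr_RV$ is nonzero and lies in $\mathcal P$. Let $\nu$ be one of its highest weights, so that $\nu\le\mu+\mu'$. Proposition \ref{Pro:slope}(1) gives
$$R\le m(\nu|\rho)\le m(\mu|\rho)+m(\mu'|\rho)\le i+j.$$
This is a contradiction if $\varepsilon(n)=0$, and Theorem \ref{Th:weak} is proved.

If $\varepsilon(n)=1$, all three inequalities are equalities. Since $n\ge0$ and $M\ne0$, neither $E$ nor $E'$ is $\C\vac$. Hence $i,j>0$, and so $\mu$, $\mu'$ and $\nu$ are nonzero. This contradicts Proposition \ref{Pro:slope}(2). Thus \eqref{eq:good} holds, and $V$ is graded unitary.

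For uniqueness, take any graded unitary filtration with $V_1\subset F_1$. By \eqref{eq:good} and adjunction, $\g$ preserves its spaces $V^R$, and the positive modes map $V^R$ into $V^R\oplus V^{R-1}$. So Proposition \ref{Pro:R} applies. \qed

\subsection{Proof of Theorem \ref{MainThm}(2)}
Let $\mathcal H=\bigoplus_NV_N/F_{N-1}V_N$. Since $y_{(-l)}V_{N-l}\subset F_{N-1}$ for $l\ge2$, the ring $\mathcal H$ is a quotient of Zhu's $C_2$-algebra, hence of $S(\g)$.

By \cite{Ara}, the reduced $C_2$-algebra is $\C[\overline\OO_q]$. Under our hypotheses there are two possibilities. Either $q>h$ and $\overline\OO_q$ is the nilpotent cone $\mathcal N$, or $\g$ is simply-laced, $q=h-1$ and $\OO_q$ is the subregular orbit; see also the tables in \cite{AvEM}.

We have seen that the invariants of positive degree vanish in $\mathcal H$. By \cite{Kos}, $\mathcal H$ is a quotient of $\C[\mathcal N]$. If $q=h-1$, the ideal of $\overline\OO_q$ in $\C[\mathcal N]$ is generated by a copy of the adjoint representation in degree $h-1$ \cite{Bro}. This copy vanishes in $\mathcal H$ by Proposition \ref{Pro:slope}(2), because $\mathcal H\subset\mathcal P$ and $m=1$. So in all cases $\mathcal H$ is a quotient of $\C[\overline\OO_q]$.

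It remains to show that the projection $\pi\colon V\to\C[\overline\OO_q]$ kills every $F_{N-1}V_N$. We first check that each highest weight $\mu$ of $\C[\overline\OO_q]_N$ satisfies
\begin{equation}\label{eq:Higgs}
\kappa N\le(\mu|\rho).
\end{equation}
The variety $\overline\OO_q$ is swept out by the conjugates of a nilradical $\uu$. This is the nilradical of a Borel subalgebra if $q>h$, and that of any minimal parabolic subalgebra if $q=h-1$. A lowest weight vector restricts nontrivially to $\uu$, so the dual weight $\mu^*$ is a sum of $N$ roots of $\uu$.

If $q>h$, this gives $N\le\hgt\mu\le\check r(\mu|\rho)$, while $\kappa\check r\le1$. If $q=h-1$, it gives $N\le\hgt\mu^*-n_i$ for every coefficient $n_i$ of $\mu^*$ in the simple roots. Averaging over $i$, we get
$$N\le(1-1/\operatorname{rk}\g)(\mu|\rho)\le(1-1/h)(\mu|\rho).$$
This proves \eqref{eq:Higgs}.

Now let $N$ be minimal with $\pi(F_{N-1}V_N)\ne0$. Choose a highest weight vector $v\in F_{N-1}V_N$ for $\g$ with $\pi(v)\ne0$. By \eqref{eq:s} and \eqref{eq:Higgs} we have $s\le0$, so $v\in\n_-F_{N-2}$ by Lemma \ref{Lem:support}(2).

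The map $\pi$ kills $y_{(-l)}V$ for $l\ge2$. By minimality it also kills $y_{(-1)}F_{N-2}V_{N-1}$. Hence $\pi(v)$ lies in the image of the negative root vectors of $\g$. This is impossible for a nonzero highest weight vector. \qed

\end{document}
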